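\documentclass{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dep}{dp}

\title{On the linear independence of p-adic multi-zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every prime $p$, the $p$-adic multi-zeta values of weight at most $k$ span a $\Q$-space of dimension at least $2^{k/9}/(100\,k\,p^{1/3})$. In particular, one of them, of weight at most $4\log_2p+131$, is irrational. The idea is to pair functions on two copies of the thrice punctured line by taking residues along the graph of frobenius, to make the resulting linear forms small by the box principle, and to show by a division formula that these forms span a space containing $1$. The main result is Theorem \ref{main}.
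\end{abstract}

\maketitle

\section{Introduction}

The real multi-zeta values go back to Euler, and are the sums
$$
\sum_{0<n_1<\cdots<n_r}n_1^{-s_1}\cdots n_r^{-s_r}.
$$
They describe the comparison between the Betti and de Rham fundamental groups of $X:=\mathbb{P}^1\setminus\{0,1,\infty\}$. Using the crystalline frobenius in place of this comparison, Deligne obtained $p$-adic numbers $\zeta_p(s_r,\dots,s_1)$, which are studied in \cite{U1}. Furusho gave a second construction, which leads to the same $\Q$-spaces \cite{Fu}. We call $\sum s_i$ the {\it weight} and $r$ the {\it depth}. Yamashita proved that the values of weight $k$ span a space of dimension $O(\vartheta^k)$, where $\vartheta=1.3247\ldots$ is the real root of $t^3=t+1$ \cite{Ya}. This rate of growth is expected to be the true one.

Much less is known about lower bounds. \"Unver raised the problem of linear independence in \cite{U2}, and as a first step he embedded the algebra of these numbers in an algebra of regularized series. The independence results that we have found in the literature all concern depth one. Calegari proved that $\zeta_2(3)$ and $\zeta_3(3)$ are irrational \cite{Ca}. For a general prime, Sprang proved that $\zeta_p(3),\zeta_p(5),\dots,\zeta_p(k)$ span a space of dimension $\gg\log k$ for $k$ large \cite{Sp}, and Lai improved the constant \cite{La}. Lai and Sprang showed that $\gg_p\sqrt{k/\log k}$ of these numbers are irrational \cite{LS}. For $p\geq5$, Lai, Lupu and Sprang found an irrational one of weight at most $p+p/\log p+5$ \cite{LLS}.

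Our aim is to prove that the dimension grows exponentially, for every prime. If $\cZ_{\leq k}$ denotes the span of $1$ and the values of weight at most $k$, we show that
$$
\dim_\Q\cZ_{\leq k}\ \geq\ \frac{2^{k/9}}{100\,k\,p^{1/3}}\qquad\text{for all $p$ and all $k\geq1$.}
$$
A bound of the same exponential order holds in each sufficiently large weight separately. The dependence on $p$ is explicit, and gives an irrational value of weight at most $4\log_2p+131$. We also obtain polynomial lower bounds in bounded depth.

The main difficulty is to find small linear forms which involve only $p$-adic multi-zeta values. Products of the coefficients of the overconvergent frobenius have singularities at all $p$-th roots of unity, so integrating them leads to cyclotomic values. We therefore keep the source and the target of frobenius as two independent variables, and work on $X\times X$.

In \S2, we define a linear functional $\lambda$ on polynomials in two variables with coefficients in the shuffle algebra. It is a sum of three residues, modelled on the residue formula for the cup product on a curve. Proposition \ref{formula} evaluates it in closed form, and shows that its values are linear forms in $p$-adic multi-zeta values with controlled denominators.

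In \S3, we prove that for {\it any} non-zero $F$, the number $1$ is a rational linear combination of the $\lambda(FG)$, where $G$ has about twice the weight and twice the degree of $F$. This is Proposition \ref{zero}, and it takes the place of a Shidlovsky-type lemma. The identity behind it is an algebraic version of the Cauchy--Fantappi\`e kernels in Berndtsson's division formula \cite{Be}.

In \S4, we find an $F$ for which all the $\lambda(FG)$ are $p$-adically small. The number of conditions on $F$ is polynomial in the weight, whereas the number of unknowns is exponential. The use of a non-explicit auxiliary function to bound a dimension of this kind follows Fischler's work on real odd zeta values \cite{Fi}. Large families of linear forms, arranged in moment matrices, are also used in \cite{Br} and \cite{FLSZ}. We then prove Theorem \ref{main} and its corollaries.

\section{Residues}

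Fix a prime $p$, and let $R:=\Q_p\langle\langle e_0,e_1\rangle\rangle$. For a word $w$, let $|w|$ be its length and $\dep(w)$ the number of letters $e_1$ in it. We call these its weight and depth, and write $a[w]$ for the coefficient of $w$ in $a\in R$. Convergence and analyticity of $R$-valued functions are understood coefficient by coefficient.

We use the following from \cite{U1}; see also \cite[\S3]{U2}. There is a group-like $g\in R$, with $g[e_0]=g[e_1]=0$, such that
$$
g[e_0^{s_r-1}e_1\cdots e_0^{s_1-1}e_1]=p^{\sum s_i}\zeta_p(s_r,\dots,s_1).
$$
Put $e_1^*:=g^{-1}e_1g$. There is a group-like rigid analytic function $\fg$ on $\mathbb{P}^1\setminus\{|z-1|<1\}$, with $\fg(0)=1$, which satisfies \cite[(1) p.~133]{U1}
\begin{equation}\label{unver}
d\fg=p(e_0\fg-\fg e_0)\frac{dz}{z}+e_1\fg\,\frac{d(z^p)}{z^p-1}-p\,\fg e_1^*\frac{dz}{z-1}.
\end{equation}

Let $\cZ_{k,r}$ be the $\Q$-span of the $g[w]$ with $|w|\leq k$ and $\dep(w)\leq r$, and let $\cZ$ be the union of these spaces. By the shuffle formula, $\cZ_{k,r}$ is spanned by $1$ and the $p$-adic multi-zeta values of weight at most $k$ and depth at most $r$. Moreover $\cZ_{k,r}\cZ_{k',r'}\subseteq\cZ_{k+k',r+r'}$.

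We call $a\in R$ {\it admissible} if $a[w]\in\cZ_{|w|,\dep(w)}$ for all $w$. Admissible series form a $\Q$-algebra. It contains $e_0$, $e_1$ and $g$, and the inverse of each of its elements with non-zero constant term. If $a$ and $b$ are admissible, then
\begin{equation}\label{drop}
(ae_1^*b)[w]\in\cZ_{|w|-1,\dep(w)-1},
\end{equation}
where the right hand side is $0$ if $\dep(w)=0$. In particular, if we write $e_1^*=v_0e_0+ve_1$, then $v$ is admissible, with constant term $1$.

Let $e_\infty:=-e_0-e_1$, $\varphi(z):=z^{-p}$, and
$$
\Omega_1(x):=\frac{e_\infty}{x}+\frac{e_1}{x-1},\qquad \Omega_2(z):=\frac{pe_0}{z}+\frac{pe_1^*}{z-1}.
$$
Then (\ref{unver}) reads
\begin{equation}\label{ode}
d\fg=\Omega_1(\varphi)\,\fg\,d\varphi-\fg\,\Omega_2\,dz.
\end{equation}
Put $\rho:=p^{-1/(p-1)}$. The next lemma is the usual overconvergence of frobenius, cf.\ \cite{Ja}.

\begin{lemma}\label{over}
The function $\fg$ is analytic on the disc $\mathcal{D}:=\{|z-1|>\rho\}\cup\{\infty\}$.
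\end{lemma}

\begin{proof}
Each $\fg[w]$ is a power series in $u:=1/(z-1)$, which converges for $|u|\leq1$. The $p$-th roots of unity lie outside $\mathcal{D}$. By (\ref{unver}) and induction on $|w|$, the derivative of $\fg[w]$ is meromorphic for $|u|<\rho^{-1}$, with possible poles only at $u=0$ and $u=-1$. It has no poles at these points, so its Taylor series converges for $|u|<\rho^{-1}$. Integration does not change the radius of convergence.
\end{proof}

Let $\mathcal{A}$ be the annulus $\rho<|z-1|<1$. On it we have $|\varphi-1|=|z-1|^p<1$. For a form on $\mathcal{A}$, let $\Res_{\mathcal A}$ be the coefficient of $dz/(z-1)$ in its Laurent expansion. If a form is analytic on $\mathcal{D}$, except for poles at $0$ and $\infty$, then subtracting its principal parts shows that
\begin{equation}\label{resthm}
\Res_{\mathcal A}+\Res_\infty+\Res_0=0.
\end{equation}

Let $f\in R[x]$ and $q\in(z-1)^{-1}R[z]$. The equation $I'+I\Omega_1=f$ has a unique solution $I_0$ in $xR[[x]]$ and a unique solution $I_1$ in $(x-1)R[[x-1]]$. The equation $J'-\Omega_2J=q$ has a unique solution $J$ in $zR[[z]]$. Indeed, the recursions for the coefficients only require inverting elements of $R$ whose constant terms are positive integers. By induction on the weight, these series converge on the corresponding open unit discs.

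\begin{definition}\label{pairing}
With this notation, we let
$$
\langle f,q\rangle:=\Res_{\mathcal A}I_1(\varphi)\,\fg\,q\,dz+\Res_\infty I_0(\varphi)\,\fg\,q\,dz-\Res_0f(\varphi)\,\fg\,J\,d\varphi\ \in R.
$$
\end{definition}

This pairing is left $R$-linear in $f$ and right $R$-linear in $q$.

\begin{lemma}\label{stokes}
If $P\in x(x-1)R[x]$ and $Q\in zR[z]$, then
$$
\langle P'+P\Omega_1,\,q\rangle=0\qquad\text{and}\qquad\langle f,\,Q'-\Omega_2Q\rangle=0.
$$
\end{lemma}

\begin{proof}
For any local solutions $I$ and $J$ of the two equations above, (\ref{ode}) gives
$$
d\big(I(\varphi)\fg J\big)=f(\varphi)\fg J\,d\varphi+I(\varphi)\fg q\,dz,
$$
and an exact form has no residue. In the first case $I_0=I_1=P$, so the pairing is the sum of the three residues of $P(\varphi)\fg q\,dz$. In the second case $J=Q$, so it is the sum of the three residues of $-f(\varphi)\fg Q\,d\varphi$. Both sums vanish by (\ref{resthm}).
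\end{proof}

\begin{proposition}\label{formula}
For $i,j\geq0$, we have
$$
\langle x^i,z^j\rangle=-p\,A_i\,v^{-1}e_1^*\,B_j,
$$
where $A_0=(1-e_0)^{-1}$, $B_0=(1-pe_0-pe_1^*)^{-1}$, and
\begin{align*}
A_i&=(i+1-e_0)^{-1}(i+e_\infty)A_{i-1},\\
B_j&=B_{j-1}(j-pe_0)(j+1-pe_0-pe_1^*)^{-1}.
\end{align*}
\end{proposition}

\begin{proof}
The recursions follow from Lemma \ref{stokes}, with $P=x^i(x-1)$ and $Q=z^j(z-1)$. Taking $Q=z$ gives
$$
\langle1,1\rangle(1-pe_0-pe_1^*)=pCe_1^*,\qquad C:=\Big\langle1,\frac1{z-1}\Big\rangle.
$$
So we need to show that $C=-(1-e_0)^{-1}v^{-1}$. Take $f=1$ and $q=1/(z-1)$, and write $\equiv$ for congruence modulo the left ideal $Re_0$.

The residue at $\infty$ in the definition of $C$ is zero, since $I_0(\varphi)$ vanishes there. From $d(I_1(\varphi)\fg)=\fg\,d\varphi-I_1(\varphi)\fg\,\Omega_2\,dz$ and (\ref{resthm}), we obtain
$$
\Res_{\mathcal A}I_1(\varphi)\fg\,\frac{pe_1^*\,dz}{z-1}\equiv\Res_{\mathcal A}I_1(\varphi)\fg\,\Omega_2\,dz=\Res_{\mathcal A}\fg\,d\varphi=-\Res_0\fg\,d\varphi.
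$$
Hence, if we put $Y:=\fg\,(1+pJe_1^*)=\sum Y_nz^n$, then
$$
pCe_1^*\equiv-\Res_0Y\,d\varphi=pY_p.
$$
We have $(1+pJe_1^*)'\equiv\Omega_2(1+pJe_1^*)$, and therefore $dY\equiv\Omega_1(\varphi)Y\,d\varphi$. This says that
$$
zY'\equiv p\Big(e_0+e_1\frac{z^p}{z^p-1}\Big)Y.
$$
Since $Y_0=1$, the coefficient of $z^p$ gives $(1-e_0)Y_p\equiv-e_1$. Thus
$$
Cve_1\equiv Ce_1^*\equiv-(1-e_0)^{-1}e_1,
$$
and so $Cv=-(1-e_0)^{-1}$.
\end{proof}

Let $\cO$ be the $\Q$-algebra spanned by the words, with the shuffle product. We view a word $w$ as the linear function $a\mapsto a[w]$ on $R$. Evaluation at a group-like element is then a ring homomorphism. Let $\cO_{k,r}$ be spanned by the words of weight at most $k$ and depth at most $r$. Its dimension is
$$
N(k,r):=\sum_{j=0}^r\binom{k+1}{j+1}.
$$
Let $\cB_{k,r}\subseteq\Q_p\otimes\cO$ be the $\Q$-span of the products $\zeta w$, where $\zeta\in\cZ_{k',r'}$, $k'+|w|\leq k$ and $r'+\dep(w)\leq r$. These spaces are finite dimensional, and $\cB_{k,r}\cB_{k',r'}\subseteq\cB_{k+k',r+r'}$. Let $\cB$ be their union.

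We also write $(x_1,x_2)$ for $(x,z)$, and put $\pi_i:=x_i(x_i-1)$. For $F\in\cB\otimes\Q(x,z)$, define $\nabla_1F$ and $\nabla_2F$ by
$$
(\nabla_1F)(a):=\partial_xF(a)+F(\Omega_1a),\qquad(\nabla_2F)(a):=\partial_zF(a)-F(a\Omega_2),
$$
for $a\in R$. These operators commute. They are derivations, because $e_0$, $e_1$ and $e_1^*$ are primitive. By (\ref{drop}), $\pi_i\nabla_i$ preserves $\cB_{k,r}[x,z]$. It raises the degree in $x_i$ by at most one, and does not raise the degree in the other variable. The operator $\pi_1\nabla_1$ also preserves $\cO_{k,r}[x,z]$.

\begin{definition}
Let $\lambda$ be the $\Q_p$-linear functional on $(\Q_p\otimes\cO)[x,z]$ given by
$$
\lambda(x^iz^jw):=\langle x^i,z^j\rangle[w].
$$
\end{definition}

Let $\Delta_m:=\operatorname{lcm}(1,\dots,m)$. By the prime number theorem, $\log\Delta_m=m+o(m)$.

\begin{corollary}\label{lambda}
(i) If $G\in\cB[x,z]$ is divisible by $\pi_i$, then $\lambda(\nabla_iG)=0$.

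(ii) For $f\in\Q[x,z]$, we have $\lambda(f)=\lambda(fe_0)=0$ and
$$
\lambda(fe_1)=-p\int_0^1\!\!\int_0^1f\,dx\,dz.
$$

(iii) The functional $\lambda$ maps $\cB_{k+1,r+1}[x,z]$ into $\cZ_{k,r}$. Fix a basis of $\cZ_{k,r}$ and an element $\gamma\in\cB_{k+1,r+1}$. There is an integer $c\geq1$ such that, for all $m$ and all $i,j<m$, the coordinates of $c\,\Delta_m^{k+2}\lambda(x^iz^j\gamma)$ are integers of size $O(m^k\Delta_m^{k+2})$.
\end{corollary}

\begin{proof}
Part (i) is Lemma \ref{stokes}. Part (ii) follows from Proposition \ref{formula}, since the constant terms of $A_i$ and $B_j$ are $1/(i+1)$ and $1/(j+1)$. The first statement in (iii) follows from the same proposition and (\ref{drop}).

For the second, note that each of $(i+1)A_i$ and $(j+1)B_j$ is a product of fewer than $2m$ factors $(1+a/s)^{\pm1}$. Here $1\leq s\leq m$, and $a$ belongs to a fixed finite set of admissible series without constant term. On expanding, $(i+1)(j+1)\langle x^i,z^j\rangle$ becomes a combination of products
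$$
a_1\cdots a_l\,v^{-1}e_1^*\,a_{l+1}\cdots a_t,
$$
with coefficients in $\Delta_m^{-t}\mathbb{Z}$ of size $O(m^t)$. Only the finitely many products with $t\leq k$ contribute to words of weight at most $k+1$.
\end{proof}

\section{Non-vanishing}

We begin with two lemmas. The first is the standard argument for the linear independence of iterated integrals over rational functions, cf.\ \cite{DDMS}.

\begin{lemma}\label{unit}
Let $F\in\cO_{k,r}[x,z]$ be non-zero, and put $F_j:=(\pi_1\nabla_1)^jF$. Then
$$
1=\sum_{0\leq j<N(k,r)}f_jF_j
$$
for some $f_j\in\Q(x,z)$.
\end{lemma}

\begin{proof}
The $\Q(x,z)$-span $W$ of these $F_j$ is stable under $\nabla_1$, since $\dim\cO_{k,r}=N(k,r)$. Choose a non-zero $G=\sum G_ww\in W$ whose top weight $l$ is minimal and which, subject to this, involves as few words of weight $l$ as possible. Scale it so that $G_{w_0}=1$ for one such word $w_0$. By minimality $\nabla_1G=0$. In particular, the $G_w$ with $|w|=l$ do not depend on $x$.

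Suppose that $l\geq1$, and delete the first letter of $w_0$ to get a word $w$. The coefficient of $w$ in $\nabla_1G$ is
$$
\partial_xG_w-\frac{G_{e_0w}}{x}+\frac{G_{e_1w}}{x(x-1)}=0.
$$
Taking residues at $x=1$ and $x=0$ gives $G_{e_1w}=G_{e_0w}=0$, a contradiction. So $l=0$ and $G=1$.
\end{proof}

Let $u_1,u_2$ be new variables, and put
$$
t_0:=\frac1{u_1u_2^p},\qquad t_1:=\frac{u_1-1}{u_1(u_2-1)^p}.
$$
For $\nu=0,1$, the word $e_\nu$ satisfies
\begin{equation}\label{dlog}
\nabla_ie_\nu=\partial_{x_i}\log t_\nu(x_1,x_2).
\end{equation}

\begin{lemma}\label{torus}
Let $\alpha$ be a closed rational $1$-form on $\mathbb{C}^2$, and let $\eta$ be a rational $2$-form with no poles outside the four lines $u_i=0,1$. Suppose that
$$
d\log t_0\wedge\alpha\qquad\text{and}\qquad d\log t_1\wedge\alpha-\eta
$$
are differentials of rational $1$-forms. Then $\eta$ has integral zero over the small tori $|u_1-1|=\epsilon_1$, $|u_2-1|=\epsilon_2$.
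\end{lemma}

\begin{proof}
Let $Y$ be a curve containing the four lines and the poles of all the forms involved. For an irreducible component $\Gamma$ of $Y$, let $r_\Gamma$ be the integral of $\alpha$ over a small meridian of $\Gamma$.

Suppose that $t_\nu$ restricts to a non-constant rational function on $\Gamma$. Then there is a loop $c$ in $\Gamma\setminus\operatorname{Sing}Y$ with $\int_cd\log t_\nu\neq0$. The tube over $c$ is a torus in $\mathbb{C}^2\setminus Y$. Since $d\log t_\nu$ has period zero on the meridian, the integral of $d\log t_\nu\wedge\alpha$ over this torus is $\pm r_\Gamma\int_cd\log t_\nu$.

Now let $\Gamma$ pass through $(1,1)$. If $t_0$ is not constant on $\Gamma$, the first hypothesis gives $r_\Gamma=0$. Otherwise $\Gamma$ is the curve $u_1u_2^p=1$. On it $t_1=(1-u_2^p)/(u_2-1)^p$, which is not constant because $p\geq2$. As $\eta$ has no pole along this curve, its integral over the tube is zero. So the second hypothesis gives $r_\Gamma=0$.

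If $U$ is a small ball around $(1,1)$, then $H_1(U\setminus Y)$ is generated by meridians of the components through $(1,1)$. Hence $\alpha$ is exact on $U\setminus Y$, and therefore so is $\eta$. For $\epsilon_1\ll\epsilon_2\ll1$, the torus in the statement lies in $U\setminus Y$.
\end{proof}

\begin{proposition}\label{zero}
Let $F\in\cO_{k,r}[x_1,x_2]$ be non-zero, of degree at most $a_i$ in $x_i$, and put $N:=N(k,r)$. Let $E\subseteq\cZ_{3k,3r}$ be the $\Q$-span of the numbers $\lambda(FG)$, where $G\in\cB_{2k+1,2r+1}[x_1,x_2]$ has degree at most $2a_i+3N+12$ in $x_i$. Then $1\in E$.
\end{proposition}

\begin{proof}
Suppose not, and choose a $\Q$-linear map $\mu:\cZ\to\Q$ with $\mu(E)=0$ and $\mu(1)=1$. Let $\mathbb{F}:=\Q(u_1,u_2)$, and extend $\mu\circ\lambda$ to an $\mathbb{F}$-linear map
$$
\Lambda:\cB\otimes_\Q\mathbb{F}[x_1,x_2]\to\mathbb{F}.
$$
We will use $\Lambda$ to construct forms which contradict Lemma \ref{torus}.

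Put $h_i:=x_i-u_i$ and $D_i:=\nabla_i+\partial_{u_i}$. The $D_i$ are commuting derivations of $\cB\otimes\mathbb{F}(x_1,x_2)$, and they kill $h_1$ and $h_2$. We consider forms in $du_1,du_2$ with coefficients in this ring, and give them the differential $D:=du_1\,D_1+du_2\,D_2$. We apply $\Lambda$ coefficientwise to forms whose coefficients are polynomial in $x_1,x_2$. By Corollary \ref{lambda}(i),
\begin{equation}\label{commute}
\Lambda(D\tau)=d\Lambda(\tau)\qquad\text{if $\tau$ is polynomial and divisible by $\pi_1\pi_2$.}
\end{equation}

{\it Step 1: a partition of unity.} With the notation of Lemma \ref{unit}, let
$$
\Phi_0:=\sum_{j<N}f_j(u_1,u_2)F_j(x_1,x_2).
$$
This equals $1$ when $(x_1,x_2)=(u_1,u_2)$. So $1-\Phi_0=h_1\psi_1+h_2\psi_2$, where $\psi_1,\psi_2\in\cO_{k,r}\otimes\mathbb{F}[x_1,x_2]$ have degree at most $a_i+N$ in $x_i$. Define
$$
\chi_i:=\Big(\frac{x_i(x_i-1)}{u_i(u_i-1)}\Big)^2,\qquad\Phi^\circ:=\chi_1\chi_2,\qquad\Psi_1^\circ:=\frac{1-\chi_1}{h_1},\qquad\Psi_2^\circ:=\chi_1\frac{1-\chi_2}{h_2},
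$$
and let $\Phi:=\Phi^\circ\Phi_0$ and $\Psi_i:=\Psi_i^\circ+\Phi^\circ\psi_i$. All of these are polynomial in $x_1,x_2$, and
\begin{equation}\label{partition}
h_1\Psi_1+h_2\Psi_2=1-\Phi,\qquad h_1\Psi_1^\circ+h_2\Psi_2^\circ=1-\Phi^\circ.
\end{equation}

Corollary \ref{lambda}(i) gives $\lambda((\pi_i\nabla_i\tilde F)G)=-\lambda(\tilde F\,\nabla_i(\pi_iG))$ for any $\tilde F,G\in\cB[x_1,x_2]$. Applying this at most $N$ times, we see that $\Lambda$ kills $F_jG$ and $(\pi_i\nabla_iF_j)G$, for $j<N$, whenever $G\in\cB_{2k+1,2r+1}[x_1,x_2]$ has degree at most $2a_l+2N+12$ in $x_l$, for $l=1,2$.

Now $\Phi$, $D_1\Phi$ and $D_2\Phi$ are combinations of the $F_j$ and the $\pi_i\nabla_iF_j$. The coefficients lie in $\pi_1\pi_2\mathbb{F}[x_1,x_2]$ and have degree at most $4$ in each variable. Therefore
\begin{equation}\label{kill}
\Lambda(\Phi G)=\Lambda(D_1\Phi\cdot G)=\Lambda(D_2\Phi\cdot G)=0,
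\end{equation}
whenever $G\in(\pi_1\pi_2)^{-1}\cB_{2k+1,2r+1}\otimes\mathbb{F}[x_1,x_2]$ has degree at most $2a_i+2N+8$ in $x_i$ as a rational function.

{\it Step 2: the kernel.} Let
$$
\sigma:=\Psi_1D\Psi_2-\Psi_2D\Psi_1,\qquad\Theta:=D\Psi_1\wedge D\Psi_2,
$$
so that $D\sigma=2\Theta$. The coefficients of these forms lie in $\cB_{2k,2r}\otimes\mathbb{F}[x_1,x_2]$, and have degree at most $2a_i+2N+8$ in $x_i$. Differentiating (\ref{partition}) gives $h_1D\Psi_1+h_2D\Psi_2=-D\Phi$. From this and (\ref{partition}), we obtain
\begin{align}
\Theta&=\Phi\Theta-D\Phi\wedge\sigma,\label{id1}\\
h_1\sigma&=D\Psi_2+\Psi_2D\Phi-\Phi D\Psi_2,\label{id2}\\
h_2\sigma&=-D\Psi_1-\Psi_1D\Phi+\Phi D\Psi_1.\label{id3}
\end{align}
We define $\sigma^\circ$ and $\Theta^\circ$ in the same way from the $\Psi_i^\circ$. They satisfy the same identities, with $\Phi^\circ$ in place of $\Phi$.

By (\ref{id1}) and (\ref{kill}), we have $\Lambda(\Theta)=\Lambda(e_0\Theta)=\Lambda(e_1\Theta)=0$. By Corollary \ref{lambda}(ii), $\Lambda$ kills $\mathbb{F}[x_1,x_2]$, so $\Lambda(\Theta^\circ)=0$. Since $\Psi_i-\Psi_i^\circ$ is divisible by $\pi_1^2\pi_2^2$, the form $\sigma-\sigma^\circ$ is divisible by $\pi_1\pi_2$. It follows from (\ref{commute}) that
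$$
\alpha:=\Lambda(\sigma-\sigma^\circ)
$$
is a closed rational $1$-form.

{\it Step 3: two relations for $\alpha$.} Fix $\nu\in\{0,1\}$. The function $t_\nu$ is a product of functions of one variable. So by (\ref{dlog}) we can write
$$
De_\nu=d\log t_\nu+h_1\beta_1+h_2\beta_2,
$$
where $\beta_i$ is $du_i$ times a rational function of $x_i$ and $u_i$ alone. This function lies in $\pi_i^{-1}\mathbb{F}[x_i]$ and has negative degree in $x_i$. Note that $D\beta_i=0$. Let
$$
\tau:=e_\nu\sigma+\Psi_2\beta_1-\Psi_1\beta_2.
$$
Using (\ref{id2}) and (\ref{id3}), we find
\begin{align*}
D\tau={}&d\log t_\nu\wedge\sigma+2e_\nu\Theta\\
&+\beta_1\wedge(\Psi_2D\Phi-\Phi D\Psi_2)-\beta_2\wedge(\Psi_1D\Phi-\Phi D\Psi_1).
\end{align*}
The second line is killed by $\Lambda$, because of (\ref{kill}).

The same formula holds for the form $\tau^\circ$ built from the $\Psi_i^\circ$. There the second line has coefficients in $\mathbb{F}[x_1,x_2]$, so it is again killed by $\Lambda$. The form $\tau-\tau^\circ$ is polynomial and divisible by $\pi_1\pi_2$. Subtracting the two formulas and applying (\ref{commute}) gives
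\begin{equation}\label{relation}
d\log t_\nu\wedge\alpha=2\Lambda(e_\nu\Theta^\circ)+d\Lambda(\tau-\tau^\circ).
\end{equation}

{\it Step 4: the contradiction.} Since $D_2\Psi_1^\circ=0$, we have
$$
2\Theta^\circ=D_1\Big(\frac{1-\chi_1^2}{h_1}\Big)\,D_2\Big(\frac{1-\chi_2}{h_2}\Big)\,du_1\wedge du_2.
$$
Corollary \ref{lambda}(ii) and $\mu(1)=1$ now give $\Lambda(e_0\Theta^\circ)=0$ and
$$
\eta:=2\Lambda(e_1\Theta^\circ)=-p\,b_1(u_1)b_2(u_2)\,du_1\wedge du_2,
$$
where $b_i$ is the integral of the $i$-th factor over $0\leq x_i\leq1$.

On these factors $D_i=\partial_{x_i}+\partial_{u_i}$, and $\chi_i$ vanishes at $x_i=0,1$. Hence $b_i$ is the sum of
$$
\frac1{1-u_i}+\frac1{u_i}
$$
and the derivative of a rational function with no poles in $\mathbb{C}\setminus\{0,1\}$. So $\eta$ has poles only on the four lines, and its integral over a small torus around $(1,1)$ is $\pm p(2\pi\sqrt{-1})^2\neq0$. Together with (\ref{relation}), this contradicts Lemma \ref{torus}.
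\end{proof}

\section{p-adic multi-zeta values}

We now express $\lambda$ in terms of evaluation at two group-like elements. Let $H_1(x)$, $H_2(z)$ and $H_3(y)$ be the power series in $x-1$, $z$ and $y$, with constant term $1$, such that
\begin{gather*}
H_1'=\Omega_1H_1-H_1\frac{e_1}{x-1},\qquad H_2'=\Omega_2H_2-H_2\frac{pe_0}{z},\\
H_3'=\Big(\frac{e_0}{y}+\frac{e_1}{y-1}\Big)H_3-H_3\frac{e_0}{y}.
\end{gather*}
They exist and are unique, since the recursions only require inverting $n-\operatorname{ad}(e)$, for $n\geq1$ and $e\in\{e_0,pe_0,e_1\}$. By uniqueness they are group-like. By induction on $|w|$, the $n$-th coefficient of $H_i[w]$ has $p$-adic absolute value $O(n^{|w|})$. The series $\fg H_2$ and $H_3(z^p)$ satisfy the same equation, by (\ref{ode}), so they are equal.

With a formal variable $\ell$, put
\begin{align*}
K_1&:=H_1(x)\exp(\ell e_1)H_1(\varphi(z))^{-1}\fg(z),\\
K_0&:=H_3(1/x)\exp(\ell e_0)H_2(z)^{-1}.
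\end{align*}
Both are group-like, and their coefficients at $w$ are polynomials in $\ell$ of degree at most $|w|$. The coefficients of $K_1$ are analytic for $|x-1|<1$ and $z\in\mathcal{A}$, by Lemma \ref{over}. Those of $K_0$ are power series in $1/x$ and $z$.

Define linear functionals $T_1$ and $T_0$, term by term, as follows. For $f$ analytic on $\mathcal{A}$, let
$$
T_1\big((x-1)^a\ell^bf(z)\big):=\frac{(-1)^bb!}{(a+1)^{b+1}}\Res_{\mathcal A}(\varphi-1)^{a+1}f\,dz.
$$
For $a\in\mathbb{Z}$ and $s\geq0$, let
$$
T_0(x^az^s\ell^b):=\begin{cases}p^{b+1}b!/(s+1)^{b+1}&\text{if }s+1=p(a+1),\\0&\text{otherwise.}\end{cases}
$$

\begin{lemma}\label{local}
Let $P\in(\Q_p\otimes\cO)[x,z]$ involve only monomials $x^iz^j$ with $j\leq2i$. Then
$$
\lambda(P)=T_1(P(K_1))+T_0(P(K_0)).
$$
\end{lemma}

\begin{proof}
Take $f=x^i$ and $q=z^j$ in Definition \ref{pairing}. At $\infty$ we have $I_0(\varphi)\fg q=O(z^{j-p(i+1)})=O(z^{-2})$, so there is no residue.

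Write $fH_1=\sum c_a(x-1)^a$ and $qH_2^{-1}=\sum c_s'z^s$. Differentiating shows that
\begin{align*}
I_1&=\sum_ac_a(a+1+e_1)^{-1}(x-1)^{a+1}\,H_1^{-1},\\
J&=H_2\sum_s(s+1-pe_0)^{-1}c_s'z^{s+1}.
\end{align*}
Expand the two inverses as geometric series, and use $\fg H_2=H_3(z^p)$ and $d\varphi=-pz^{-p-1}dz$. The first and third terms in Definition \ref{pairing} then become $T_1(fqK_1)$ and $T_0(fqK_0)$.
\end{proof}

Fix $k$ and $r$, put $N:=N(k,r)$, and fix a $\Q$-basis $\mathfrak{b}$ of $\cB_{2k+1,2r+1}$. Until the end of the proof of Theorem \ref{main}, the constant $C$ and the implied constants may depend on $p$, $k$, $r$ and the chosen bases, but not on $n$ or $M$.

\begin{proposition}\label{small}
Let $n\geq2$ and $M\geq10n$ be integers. There is a non-zero
$$
F=\sum_{2n\leq i<3n}\ \sum_{0\leq j<n}\ \sum_{w}F_{i,j,w}\,x^iz^jw\ \in\ \cO_{k,r}[x,z],
$$
with integer coefficients, such that
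\begin{equation}\label{height}
\log\max|F_{i,j,w}|\leq\frac{33(k+1)pM^2}{Nn^2}\,M\log p,
\end{equation}
and such that $|\lambda(FG)|_p\leq n^{O(1)}p^{-M}$ for all $G=x^iz^j\gamma$ with $i<7n$, $j<3n$ and $\gamma\in\mathfrak{b}$.
\end{proposition}

\begin{proof}
The $F$ of the given shape form a lattice $L$ of rank $Nn^2$. Every monomial $x^iz^j$ in $FG$ has $j<4n\leq2i$. So Lemma \ref{local} applies, and since $K_1$ and $K_0$ are group-like,
$$
\lambda(FG)=T_1\big(F(K_1)G(K_1)\big)+T_0\big(F(K_0)G(K_0)\big).
$$
We treat the two terms separately.

For a series $f=\sum c_{a,s,b}(x-1)^a(z-1)^s\ell^b$, with $a\geq0$ and $s\in\mathbb{Z}$, let
$$
\|f\|_{\rho_1,\rho_2}:=\sup|c_{a,s,b}|_p\,\rho_1^a\rho_2^s.
$$
This norm is submultiplicative. For fixed $\rho_1<1$ and $\rho<\rho_2<1$, the functions $x$ and $z$ have norm $1$. Hence $F(K_1)$ and $G(K_1)$ have norms bounded independently of $n$, $F\in L$ and $G$.

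Write $\|\cdot\|$ for the norm with $(\rho_1,\rho_2)=(p^{-1/2},\rho^{1/2})$. Then $\|\varphi-1\|=\rho^{p/2}<p^{-1/2}$. Therefore $|T_1(f)|_p=O(\|f\|)$, for $f$ of degree at most $3k+1$ in $\ell$.

Comparing with the norms at $(p^{-1/4},\rho^{1/4})$ and $(p^{-1/4},\rho^{3/4})$, we see that the coefficients of $F(K_1)$ satisfy
$$
|c_{a,s,b}|_p\,p^{-a/2}\rho^{s/2}\leq Cp^{-a/4}\rho^{|s|/4}.
$$
The right hand side is at most $Cp^{-M}$, unless $a<4M$ and $|s|<4(p-1)M$. Since $b\leq k$, this leaves at most $32(k+1)(p-1)M^2$ triples $(a,s,b)$. For each of them, the left hand side is at most $C$ on $L$, so it is at most $Cp^{-M}$ on a subgroup of index at most $p^M$. On the intersection of these subgroups, $\|F(K_1)\|\leq Cp^{-M}$, and the first term is $O(p^{-M})$.

For the second term, note that the exponents of $x$ are less than $3n$ in $F(K_0)$, and less than $7n$ in $G(K_0)$. The functional $T_0$ only sees monomials $x^az^s\ell^b$ with $a\geq0$ and $s<p(a+1)$. So the only coefficients of $F(K_0)$ which matter are those with
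$$
-7n<a<3n,\qquad0\leq s<10pn,\qquad b\leq k.
$$
There are at most $100(k+1)pn^2$ of these. They have $p$-adic absolute value at most $n^{O(1)}$, uniformly on $L$. The same is true of the relevant coefficients of $G(K_0)$, and of the values of $T_0$ on the relevant monomials. For each of these coefficients of $F(K_0)$, we gain a factor $p^{-M}$ on a subgroup of index at most $p^M$. On the intersection, the second term is at most $n^{O(1)}p^{-M}$.

Since $M\geq10n$, the number of subgroups used is at most $S:=33(k+1)pM^2$. Their intersection has index at most $p^{MS}$ in $L$. By the box principle, it contains a non-zero element whose coordinates have size at most $p^{MS/(Nn^2)}$.
\end{proof}

\begin{theorem}\label{main}
For every prime $p$ and all $k,r\geq0$, we have
$$
\dim_\Q\cZ_{3k,3r}\ \geq\ \frac{1}{100(k+1)}\Big(\frac{N(k,r)}{p}\Big)^{1/3}.
$$
\end{theorem}

\begin{proof}
Let $d$ be this dimension, and fix a basis of $\cZ_{3k,3r}$ which contains $1$. Let $n$ be large, put $M:=90(k+1)dn$, and take $F$ as in Proposition \ref{small}. Apply Proposition \ref{zero}, with $a_1=3n$ and $a_2=n$. Since $n>3N+12$, it shows that $1$ lies in the $\Q$-span of the $\lambda(FG)$, with $G$ as in Proposition \ref{small}.

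The products $FG$ have degree less than $10n$ in each variable. By Corollary \ref{lambda}(iii), there is an integer $c\geq1$, independent of $n$, such that the numbers $c\,\Delta_{10n}^{3k+2}\lambda(FG)$ have integer coordinates. These coordinates have size at most $A$, where $A\geq1$ and
\begin{equation}\label{sizeA}
\log A\leq\log\max|F_{i,j,w}|+30(k+1)n+o(n).
\end{equation}
The numbers themselves have $p$-adic absolute value at most $n^{O(1)}p^{-M}$.

Choose among them a basis $L_1,\dots,L_s$ of their span, so that $s\leq d$. Choose a non-zero $s\times s$ minor $\delta$ of the matrix of their coordinates. Since $1$ is in the span, Cramer's rule shows that $\delta=\delta\cdot1$ is a $\mathbb{Z}$-linear combination of the $L_i$. As $\delta$ is a non-zero integer,
$$
1\leq|\delta|\,|\delta|_p\leq d!\,A^d\,n^{O(1)}p^{-M}.
$$
Taking logarithms, and using (\ref{height}) and (\ref{sizeA}), we get
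$$
M\log p\leq\frac{33(k+1)pM^2d}{Nn^2}\,M\log p+\frac M3+o(n).
$$
Since $\log p>2/3$, the fraction in front of $M\log p$ must be at least $1/2$. This means that
$$
N\leq66\cdot90^2\,p\,(k+1)^3d^3<10^6\,p\,(k+1)^3d^3.\qedhere
$$
\end{proof}

Let $\cZ^{(k)}$ be the span of the values of weight exactly $k$, with $\cZ^{(0)}=\Q$. Thus $\cZ_{\leq k}=\cZ_{k,k}=\sum_{j\leq k}\cZ^{(j)}$.

\begin{corollary}\label{exp}
For every prime $p$ and every $k\geq1$,
$$
\dim_\Q\cZ_{\leq k}\geq\frac{2^{k/9}}{100\,k\,p^{1/3}}.
$$
Moreover, there is a $c_p>0$ such that $\dim_\Q\cZ^{(k)}\geq c_p2^{k/9}/k^2$ for all $k>8p^2$.
\end{corollary}

\begin{proof}
The first bound is trivial for $k<6$. Otherwise let $m:=\lfloor k/3\rfloor$. Then $N(m,m)=2^{m+1}-1\geq2^{k/3}$ and $m+1\leq k$, so it follows from Theorem \ref{main}.

For the second, let $s\geq3$ be odd, with $(p-1)\mid(s-1)$. Up to a non-zero rational factor, $\zeta_p(s)$ is the Kubota--Leopoldt value at $s$ \cite[p.~140]{U1}. It is therefore a non-zero rational multiple of a $p$-adic limit of Bernoulli numbers, whose indices are even multiples of $p-1$. These have absolute value $p$, by the von Staudt--Clausen theorem, so $\zeta_p(s)\neq0$.

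This applies to the coprime weights $2p-1$ and $4p-3$. Taking products, we see that $\cZ^{(j)}\neq0$ for all $j\geq8p^2$. Multiplication by a non-zero element then embeds $\cZ^{(j)}$ in $\cZ^{(k)}$, for each $j\leq k-8p^2$. Hence $\dim\cZ_{\leq k-8p^2}\leq k\dim\cZ^{(k)}$.
\end{proof}

\begin{corollary}
(i) For every prime $p$, some $p$-adic multi-zeta value of weight at most $4\log_2p+131$ is irrational, and in particular non-zero.

(ii) For every $r\geq3$, there is a $c(r)>0$ such that
$$
\dim_\Q\cZ_{3k,3r}\geq c(r)\,k^{(r-2)/3}p^{-1/3}
$$
for all $p$ and all $k\geq r$. In particular, there is an irrational value of depth at most $3r$ and weight $O_r(p^{1/(r-2)})$.

(iii) Fix $p$ and $r$. For all large $k$, some value of weight $k$ is not a $\Q$-linear combination of products, of total weight at most $k$, of values of depth at most $r$.
\end{corollary}

\begin{proof}
For (i), take $k:=\lceil4\log_2p\rceil+130$. The first bound in Corollary \ref{exp} is then at least $2^{k/36+65/6}/(100k)$. This is increasing for $k\geq130$, and exceeds $1$ at $k=130$.

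Part (ii) follows from Theorem \ref{main}, since $N(k,r)\geq\binom{k+1}{r+1}$.

For (iii), there are at most $j^r$ values of weight $j$ and depth at most $r$. The product $\prod_{j\geq1}(1-t^j)^{-j^r}$ converges for $|t|<1$. So the number of products in question grows more slowly than any exponential in $k$, and we conclude by Corollary \ref{exp}.
\end{proof}

\begin{remark}
Theorem \ref{main} does not single out any particular value, and it leaves open the question whether $\zeta_p(2k+1)\neq0$ for all $p$ and $k$. The rate $2^{1/9}=1.080\ldots$ is also smaller than the expected rate $\vartheta$. One factor $3$ in the exponent comes from the identity (\ref{id1}), which is cubic in $F$. The other comes from imposing about $M^2$ conditions, each to precision $p^{-M}$.
\end{remark}

\begin{remark}
In each weight, Furusho's $p$-adic multiple zeta values span the same space $\cZ^{(k)}$ \cite[Theorem 2.8, Examples 2.10]{Fu}. So Corollary \ref{exp}, and the existence of an irrational value of weight at most $4\log_2p+131$, hold for them as well.
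\end{remark}

\end{document}
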